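# Which bubble towers occur for equivariant wave maps?

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every finite-energy $k$-equivariant wave map $\mathbb R^{1+2}\to\mathbb S^2$ resolves into radiation and a tower of harmonic maps, each carrying a sign. For every $k\ge2$ we determine exactly which sign sequences occur, in finite and in infinite time. For $k=1,2$ the signs always alternate. Consequently, *all* data with $|u(\infty)-u(0)|\ge2\pi$ blow up in finite time. For $k\ge3$, every sign sequence occurs.

## 1. Introduction

The $k$-equivariant wave maps equation is
$$u_{tt}-\Delta u+r^{-2}f(u)=0,\qquad f(u)=\tfrac{k^2}2\sin2u,\qquad \Delta=\partial_r^2+r^{-1}\partial_r. \tag{1.1}$$
Let $\langle\cdot,\cdot\rangle$ and $\|\cdot\|_2$ refer to $L^2(r\,dr)$. Put $\|g\|_H^2=\|g_r\|_2^2+k^2\|g/r\|_2^2$, $\mathcal E=H\times L^2$ and $\vec u=(u,u_t)$. The norm $\mathcal E(R)$ is the restriction to $r\le R$. Finite-energy data split into classes $\mathcal E_{\ell,m}$, where $u(0)=\ell\pi$ and $u(\infty)=m\pi$. The harmonic map is $Q=2\arctan r^k$, and $Q_\lambda=Q(\cdot/\lambda)$.

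The soliton resolution theorem ([JL5, Theorem 1]; also [DKMM] for $k=1$) implies the following. For each finite-energy solution with maximal time $T_+$, there are $N\ge0$, signs $\iota_j$ and continuous scales $\lambda_j(t)$ such that
$$\Big\|\vec u(t)-\Big(\ell\pi+\sum_{j=1}^N\iota_jQ_{\lambda_j(t)},0\Big)\Big\|_{\mathcal E(\lambda_{N+1}/2)}+\sum_{j=1}^N\frac{\lambda_j}{\lambda_{j+1}}\to0\quad\text{as }t\to T_+. \tag{1.2}$$
Here $\lambda_{N+1}=T_+-t$ if $T_+<\infty$. If $T_+=\infty$, then $\lambda_{N+1}=t$ and $m-\ell=\sum\iota_j$. We call $(\iota_1,\dots,\iota_N)$ the *pattern* of $u$. Jendrej and Lawrie ask which configurations are realized [JL5], and they single out the case of equal signs as open [JL4].

### Previous results

- One-bubble blow-up was constructed in [KST, RS, RR].
- Jendrej [J] constructed a global two-bubble with opposite signs for $k\ge2$. Jendrej and Lawrie classified the dynamics at that energy [JL1] and, for $k\ge4$, obtained an expansion and uniqueness [JL2, JL3]. Rodriguez [Ro] excluded such pure two-bubbles for $k=1$.
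- Hwang and Kim [HK] realized every *alternating* pattern in infinite time for $k\ge3$. They left $k=2$ open.
- Krieger and Palacios [KP, Theorem 1.1], following Jendrej and Krieger [JK], realized every *alternating* pattern in finite time for $k=2$.

Restrictions on towers are known for the heat flow [KM, Ki] and for the three-dimensional critical wave equation [Sh]. For (1.1), to my knowledge, no restriction on the pattern of a general solution was known, and neither was any non-alternating example.

### New results

**Theorem 1.** *Let $k\in\{1,2\}$. The pattern of every finite-energy solution alternates: $\iota_{j+1}=-\iota_j$ for all $j$.*

Alternating signs satisfy $|\sum\iota_j|\le1$. This gives a blow-up criterion with no assumption on the size or shape of the data.

**Corollary.** *Let $k\in\{1,2\}$ and $|m-\ell|\ge2$. Every solution with data in $\mathcal E_{\ell,m}$ blows up in finite time, in both time directions.*

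**Theorem 2.** *Let $k\ge3$ and $N\ge1$. Every $\iota\in\{\pm1\}^N$ is the pattern of a solution that blows up in finite time, and also of a smooth forward-global solution. In particular, every class $\mathcal E_{\ell,m}$ contains smooth forward-global solutions.*

**Theorem 3.** *Let $k=2$. Every alternating pattern is realized by a forward-global solution without radiation.*

Together with [KP], these results give the following table, valid both in finite and in infinite time.

| Equivariance class | Patterns that occur |
|---|---|
| $k\ge3$ | all |
| $k=2$ | exactly the alternating ones |
| $k=1$ | only alternating ones |

Whether $N\ge2$ occurs for $k=1$ remains open.

The following formal picture motivates the proofs. A small bubble in a background $z\approx c(t)r^k$ obeys $\lambda''=-\omega c\lambda^{k-1}$ with $\omega>0$. An outer bubble of the same sign therefore makes it collapse. A wave packet of amplitude $\varepsilon$ and width $L\gg\lambda$ changes $\lambda'$ by a negative quadratic term of order $\varepsilon^2(\lambda/L)^{2k-3}$. It also contributes a cubic term of either sign, of order $\varepsilon^3(\lambda/L)^{k-1}$. The cubic term can dominate exactly when $k\ge3$.

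The sign of the quadratic term comes from the Bogomol'nyi factorization, first used for Morawetz estimates in [RS]. Our constructions use the compactness scheme of Merle and Martel [Me, Ma] and the virial-corrected energies of [RSz, J, JL2]. Driving a bubble by prescribed radiation appears in [JLR].

### Conventions and standard facts

Put $\rho=\sin Q=2y^k/(1+y^{2k})$ and $\kappa=k\cos Q$. Then
$$yQ'=k\rho,\qquad y\rho'=\kappa\rho,\qquad y\kappa'=-k^2\rho^2 .$$
When a scale $\lambda$ is in use, these functions are evaluated at $y=r/\lambda$. Put $f_3(x)=k^2x-f(x)=\frac23k^2x^3+O(x^5)$ and $\Box_k=\partial_t^2-\Delta+k^2r^{-2}$. We use the identities
$$f(x+x')-f(x)-f(x')=-k^2(\sin2x\sin^2x'+\sin2x'\sin^2x),\tag{1.3}$$
$$\mathcal N:=f(Q)+f'(Q)g-f(Q+g)=2k\kappa\rho\sin^2g+f_3(g)\cos2Q.\tag{1.4}$$
We call $u$ *smooth* if $(u-\ell\pi)/r^k$ is smooth as a spatially radial function on $\mathbb R^{1+(2k+2)}$.

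We use the standard Cauchy theory [ST; JL5, §2]. It gives well-posedness in the energy space, finite speed of propagation, persistence of smoothness, and continuation unless energy concentrates at $r=0$. We also use $\|g\|_\infty\le\|g\|_H$ and the Strichartz estimate [BPST]
$$\|\vec w\|_{L^\infty\mathcal E}+\|w\|_{\mathsf S}\lesssim\|\vec w(t_0)\|_{\mathcal E}+\|\Box_kw\|_{L^1L^2},\qquad \|w\|_{\mathsf S}:=\|r^{-2/3}w\|_{L^3L^6}.$$
By Hölder's inequality, $\|r^{-2}w_1w_2w_3\|_{L^1L^2}\le\prod\|w_i\|_{\mathsf S}$.

## 2. Proof of Theorem 1

### 2.1 Reduction to a bounded time interval

Suppose $j$ is the smallest index with $\iota_j=\iota_{j+1}$. After a symmetry $u\mapsto\pm u+n\pi$, the profile in (1.2) is
$$W+Q_{\lambda_j}+Q_{\lambda_{j+1}}+\sum_{i>j+1}\iota_iQ_{\lambda_i},\qquad W=\sum_{i<j}(-1)^{j-1-i}(\pi-Q_{\lambda_i}).$$
Since $W$ is an alternating sum of ordered terms, $0\le W\le\pi$.

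Fix a small $\epsilon>0$, put $\mu=\epsilon^{-1/k}$, and let $T>0$ be arbitrary. Take $t_n\to T_+$ and $h_n=\lambda_{j+1}(t_n)/\mu$. Consider $u_n(t,r)=u(t_n+h_nt,h_nr)$ on $[0,T]$.

By (1.2), $\partial_tu_n\to0$ in $L^\infty_tL^2_{\rm loc}$, so $u_n(t)\to\pi+Q_\mu$ in $L^2_{\rm loc}$ uniformly in $t$. By continuity, the rescaled $\lambda_{j+1}$ then tends to $\mu$ uniformly. Hence, uniformly on $[0,T]$,
$$\vec u_n=(W+Q_\lambda+Q_\mu,0)+o(1)\quad\text{in }\mathcal E(2),$$
where $\lambda=o(1)$ and the scales in $W$ are $o(\lambda)$. By approximation we may assume that $u_n$ is smooth. We fix $n$ large, drop the index, and prove $T\lesssim1/\epsilon$. This is a contradiction, because all constants below are independent of $\epsilon,T,n$.

Fix a smooth $m_1(y)$ supported in $[0,1]$ and equal to $-y^2$ on $[0,\frac14]$. Fix a smooth $\eta\ge-k-\frac12$ supported in $[0,9]$ such that:

- $\eta=-k-\frac12$ on $[0,\frac18]$;
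- $\eta$ is a large constant on $[\frac14,8]$;
- $\eta\ge0$ on $[8,9]$.

Then $\int\eta\rho^2y\,dy>0$. By the implicit function theorem we may change $\lambda$ by a factor $1+o(1)$ so that it is $C^1$ and $g=u-Q_\lambda$ satisfies $\int\eta\rho g\,y\,dy=0$.

Regard functions of $r$ as functions of $y=r/\lambda$. Integrals are over $0<y<2/\lambda$ unless stated otherwise. Put $b=\lambda'$, $V=\lambda u_t$ and $\hat y=\min(1,y)$. For $n$ large,
$$\lambda\le\epsilon,\quad-\epsilon\le g\le4,\quad \hat y|g|\lesssim\epsilon,\quad\int\big(V^2+\hat y^2g_y^2+\hat y^2y^{-2}g^2\big)y\,dy\lesssim\epsilon^2.\tag{2.1}$$
Let $\zeta(r)$ be a smooth nonincreasing cutoff, equal to $1$ for $r\le1$ and $0$ for $r\ge2$. On $1\le r\le2$ we have $g\approx2\epsilon r^k$ in $H^1$, $\rho\approx2(\lambda/r)^k$ and $\kappa\approx-k$, with small relative errors. Thus the following quantity is close to $8k\epsilon\lambda^k$, and in particular
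$$F:=-\int\zeta_y\,\rho\,(yg_y-\kappa g)\,dy\ge2\epsilon\lambda^k.\tag{2.2}$$
This is where the equality of the signs is used.

### 2.2 A first-order system

Let $\mathcal A=\partial_y-\kappa/y$ and $\mathcal B=\partial_y+(1+\kappa)/y$, with $\mathcal B^{-1}h=(y\rho)^{-1}\int_0^y\rho h\,z\,dz$. Equation (1.1) reads $\lambda^2u_{tt}=\mathcal B\mathcal Ag+y^{-2}\mathcal N$.

Set $\psi=\mathcal B^{-1}V$, so that $y\rho V=(y\rho\psi)_y$. Let $\partial_s=\lambda\partial_t$ at fixed $r$. Since $\partial_s\kappa=k^2b\rho^2$,
$$\partial_sg=\mathcal B\psi+kb\rho,\qquad\partial_s\psi=\mathcal Ag+E,\qquad y\rho E=\int_0^y\Big(\frac{\rho\mathcal N}z-k^2b\rho^3\psi\Big)dz.\tag{2.3}$$
Define
$$G=\int\rho^2\psi^2\frac{dy}y,\quad K=\int\rho g^2\frac{dy}y,\quad P=\int\rho|g|^3\frac{dy}y,\quad J=\int_0^8g^2y\,dy,$$
and put $\Gamma=G+P+\epsilon^2\lambda^k$. By (2.1) and Cauchy–Schwarz in the definition of $\psi$, the region $1\le r\le2$ contributes $O(\epsilon^2\lambda^k)$ to each of $G,K,P$. Let $\|\cdot\|_*$ be the norm of $L^2((0,9),y\,dy)$. Since $k\le2$, we have $\|g\|_*^2\lesssim K$.

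At fixed $y$, the operator $\lambda\partial_t$ equals $\partial_s+by\partial_y$. Differentiating the orthogonality condition gives
$$b\int\eta\rho(k\rho+yg_y)y\,dy=-\int\eta\rho Vy\,dy=\int\eta'y\rho\psi\,dy.$$
Hence $|b|\lesssim\min(\epsilon,G^{1/2})$. From $|\mathcal N|\lesssim g^2$, and Hardy's inequality in the variable $y^k$, we get
$$|y\rho E|\lesssim K+G,\qquad\int_0^9(yE)^2y^{k-1}dy\lesssim\Gamma.\tag{2.4}$$

For a weight $m(y)$ with $m(0)=0$, put $\mathsf M[m]=\lambda^{1-k}\int\zeta m\psi g\,dy$. By (2.3),
$$\begin{aligned}\lambda^k\mathsf M[m]'=\int\Big\{&\Big[\frac{(1+\kappa)\zeta m}y-\frac{(\zeta m)_y}2\Big]\psi^2-\Big[\frac{\kappa\zeta m}y+\frac{(\zeta m)_y}2\Big]g^2\\&+\zeta m(Eg+kb\rho\psi)-b\zeta(km+ym')\psi g\Big\}dy.\end{aligned}\tag{2.5}$$

### 2.3 The main inequality

Let $Y_0=\lambda^{1-k}\int\zeta\rho Vy\,dy$. Integration by parts gives
$$\lambda^kY_0'=F+\int\zeta\rho\mathcal N\frac{dy}y-k^2b\int\zeta\rho^3\psi\,dy+b\int\zeta_y(k+\kappa)y\rho\psi\,dy.$$
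The last term is $O(\epsilon^2\lambda^k)$, because $k+\kappa=O(\lambda^{2k})$ on the support of $\zeta_y$.

Put $Z_0=Y_0+\mathsf M[k\rho^2]$. In $Z_0'$ the terms $k^2b\zeta\rho^3\psi$ cancel, and the $\zeta_y$ terms of (2.5) are nonnegative. By (2.1) and (2.4),
$$\int\rho^2|Eg|\,dy\lesssim(K+G)\int\rho|g|\frac{dy}y\lesssim\sqrt\epsilon(K+G),\qquad|b|\int\rho^2|\psi g|\,dy\lesssim\epsilon G.$$
Therefore
$$\lambda^kZ_0'\ge F+\int\zeta\big[k\rho^2\psi^2+\rho(\mathcal N-2k\kappa\rho g^2)\big]\frac{dy}y-C\sqrt\epsilon(K+G)-C\epsilon^2\lambda^k.$$
By (1.4), $\mathcal N-2k\kappa\rho g^2=O(|g|^3)$. Where $|g|\ge\sqrt\epsilon$, (2.1) forces $g>0$ and $y\lesssim\sqrt\epsilon$, so there this expression is at least $cg^3$. With (2.2) we obtain
$$\lambda^kZ_0'\ge\epsilon\lambda^k+c\Gamma-C\sqrt\epsilon\,K.\tag{2.6}$$
It remains to control $K$ by $\Gamma$, up to a time derivative.

### 2.4 Control near the bubble

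Let $\chi=\mathcal B^{-1}(\eta g)$. By orthogonality, $\chi$ vanishes for $y\ge9$. Hardy's inequality gives $\|\chi/y\|_*+\|\chi_y\|_*\lesssim\|g\|_*$. At fixed $y$,
$$\lambda\partial_t\chi=\eta\psi+\mathcal B^{-1}\big(-\eta'\psi+b\eta(k\rho+yg_y)\big),$$
and the last term is $O(G^{1/2})$ uniformly. Also $\int\chi\,\mathcal Ag\,y\,dy=-\int\eta g^2y\,dy$.

Put $Z_1=\mathsf M[m_1]-\lambda^{1-k}\int\chi\psi\,y\,dy$. Using (2.4), and integrating the term with $by\psi_y$ by parts, we find
$$\begin{aligned}\lambda^kZ_1'=\int\Big\{\Big[\frac{(1+\kappa)m_1}y-\frac{m_1'}2-y\eta\Big]\psi^2+\Big[y\eta-\frac{\kappa m_1}y-\frac{m_1'}2\Big]g^2\Big\}dy&\\+\,O\big(\Gamma+\Gamma^{1/2}(K^{1/2}+\|\psi\|_*)\big).&\end{aligned}$$
The first bracket is bounded, and on $[0,\frac18]$ it equals $(k+\frac12-\kappa)y\ge y/2$. On $[0,\frac14]$ the second bracket is at least $(\kappa-k+\frac12)y\ge y/4$. By the choice of $\eta$, it is at least $y/4$ on $[\frac14,8]$ and nonnegative beyond. Thus
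$$\lambda^kZ_1'\ge\tfrac14\big(J+\|\psi\|_*^2\big)-C\big(\Gamma+\sqrt{K\Gamma}\big),\qquad\lambda^{k-1}|Z_1|\lesssim\epsilon\|\psi\|_*.\tag{2.7}$$

For the region between the bubbles, fix a smooth $\xi(y)$ increasing from $0$ on $[0,4]$ to $1$ on $[8,\infty)$. Set $\vartheta=\xi\zeta$ and $S=\int\vartheta V\,dy/y$.

### 2.5 The case $k=2$

Put
$$\Theta=\int_0^y\vartheta g\frac{dz}z,\quad\Sigma=\int_0^y\vartheta V\frac{dz}z,\quad h=\Theta(\infty),\quad K_1=\int\vartheta^2g^2y^{-3}dy.$$
Then $K\lesssim K_1+J+\Gamma$ and $\sup|\Theta|\lesssim K_1^{1/2}/\lambda$. Hardy's inequality gives $\int\Theta^2y^{-3}dy\le K_1$. Moreover $\partial_s\Theta=\Sigma+b\Theta_1$, where $\Theta_1=\int_0^y(2\vartheta\rho-z\xi'g)\,dz/z$ is bounded.

For $Z_2=-\lambda^{-1}\int\vartheta V\Theta\,dy/y$ we obtain
$$\lambda^2Z_2'=-\int\vartheta\Theta\,\lambda^2u_{tt}\frac{dy}y-\frac{S^2}2-b\int\Sigma_y\Theta_1\,dy+b\int\xi'V\Theta\,dy.$$
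On $y\ge4$,
$$y^{-1}\lambda^2u_{tt}=\partial_y(g_y/y+2g/y^2)+y^{-3}\tilde{\mathcal N},\qquad|\tilde{\mathcal N}|\le8(\rho+|g|)^2|g|\le|g|.$$
After integration by parts, the exact derivative contributes $3K_1+O(J+\Gamma+\sqrt{K_1\Gamma})$. The errors come from the two cutoffs. The term $\tilde{\mathcal N}$ contributes at most $K_1$ in absolute value.

Next use $V/y=\frac12(1+y^{-4})(y\rho\psi)_y$ and integrate by parts. This gives $|\Sigma|\lesssim|\psi|/y+G^{1/2}$ for $r\le1$, while $|\Sigma|\lesssim\epsilon$ everywhere. Hence
$$\int\Sigma_y\Theta_1\,dy=S\Theta_1(\infty)-\int\Sigma\,\partial_y\Theta_1\,dy=O(|S|+\Gamma^{1/2}).$$
The same integration by parts gives $\int\xi'V\Theta\,dy=O(G^{1/2})$ and the first of the two relations
$$\lambda Z_0=2S+O(\Gamma^{1/2}),\qquad\lambda h'=S+O(\Gamma^{1/2}).\tag{2.8}$$
The second follows from the formula for $\partial_s\Theta$.

Let $M=Z_2+C_1Z_1$ with $C_1$ large. The estimates above, (2.7) and Young's inequality give
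$$\lambda^2M'\ge c\big(K+\|\psi\|_*^2\big)-S^2-C\Gamma,\qquad\lambda|M|\lesssim\epsilon\big(K^{1/2}+\|\psi\|_*\big).$$
We remove the term $-S^2$ with an integrating factor. Put
$$Y=e^{\delta h}(Z_0+\delta M),\qquad\mathcal D=\Gamma+K+\|\psi\|_*^2+S^2.$$
By (2.8), differentiating the exponential adds $\delta[2S^2+O(|S|\Gamma^{1/2}+\Gamma+\epsilon\mathcal D)]$ to $\lambda^2e^{-\delta h}Y'$. Fix $\delta$ small, and then take $\epsilon$ small. With (2.6),
$$\lambda^2e^{-\delta h}Y'\ge\epsilon\lambda^2+c\delta\mathcal D.$$

Let $X=1+\mathcal D/\lambda^2$. Then $Y'\gtrsim\epsilon e^{\delta h}X$ and $|Y|\lesssim e^{\delta h}X^{1/2}$. Split the integral defining $h$ at $r=X^{-1/2}$. Cauchy–Schwarz on the inner part and $|g|\lesssim\epsilon$ on the outer part give $|h|\lesssim1+\epsilon\log X$. Thus $e^{\delta|h|}\lesssim X^{1/10}$, and
$$Y'\gtrsim\epsilon X^{9/10}\gtrsim\epsilon(1+|Y|)^{3/2}.$$
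This forces $T\lesssim1/\epsilon$.

### 2.6 The case $k=1$

Write $A\preceq B$ if $A\le CB+\lambda M'$ for some function $M(t)=O(1)$. By (2.7),
$$J\preceq\Gamma+\sqrt{K\Gamma}.\tag{a}$$

Take $q$ with $q(0)=0$ and $q'=\varphi^2$, where $\varphi$ is smooth, equals $1$ on $[0,1]$ and vanishes on $[2,\infty)$. Put $q_\infty=q(2)$, $a=\zeta q$ and $p=a-ya_y$. The Morawetz functional $Z_2=-\int V(ag_y+\frac p{2y}g)\,y\,dy$ is $O(\epsilon^2)$, and it satisfies
$$\begin{aligned}\lambda Z_2'={}&\int\Big[ya_yV^2-\tfrac14\big(y(p/y)_y\big)_yg^2+\frac{p\mathcal F+a\rho\mathcal N}{y^2}\Big]dy\\&-b\int V\rho\big(a\kappa+\tfrac p2\big)dy+b\int V\big(q'g_y-\tfrac12q''g\big)y^2dy,\end{aligned}$$
where
$$\mathcal F=\int_0^g\big(f(Q+x)-f(Q)\big)dx+\tfrac g2\big(f(Q+g)-f(Q)\big)=(\cos2Q+O(g))\,g^2.$$

On $8\le y\le1/\lambda$ we have $\rho\le\frac14$, and the first integrand equals
$$q_\infty\big(\cos2Q-\tfrac14+2\kappa\rho^2+O(\epsilon)\big)g^2/y^2\ge q_\infty g^2/(4y^2).$$
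Since $p=0$ for $y\le1$, the rest of the first integral is $\int q'V^2y\,dy+O(J+\Gamma)$.

The last term is $O(|b|(\int q'V^2y\,dy)^{1/2})$. In the middle term, $\rho(a\kappa+p/2)=-q_\infty/y+O(y^{-3})$ on $8\le y\le1/\lambda$. Separate off $-q_\infty\vartheta/y$ and integrate the remainder by parts using $y\rho V=(y\rho\psi)_y$. The part containing $\zeta_y$ is estimated directly by (2.1). The middle term is then $q_\infty bS+O(\Gamma)$. Hence
$$\int_0^1V^2y\,dy+\int_{y\ge8}g^2y^{-2}dy\preceq J+\Gamma+|S|\Gamma^{1/2}.\tag{b}$$

Next apply (2.5) with $m$ supported in $[0,1]$ and equal to $-y$ on $[0,\frac14]$. On $[0,\frac14]$ the coefficient of $g^2$ is $\kappa+\frac12$. Using (2.4) and $\sup_{y\le1}\psi^2\lesssim\int_0^1V^2y\,dy$, we get
$$\int_0^{1/4}g^2dy\preceq\int_0^1V^2y\,dy+J+\Gamma+\sqrt{K\Gamma}.\tag{c}$$

To control $S$, put
$$\psi^+=y^{-2}\!\int_0^y\vartheta Vz^2dz,\qquad\Theta^+=y^2\!\int_y^\infty\vartheta gz^{-3}dz,\qquad\Pi=\int_0^\infty(\psi^+)^2y^{-2}dy.$$
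Then $S=3\int_4^\infty\psi^+y^{-2}dy$, so $S^2\lesssim\Pi$. The functional $Z_3=\int\psi^+\vartheta g\,dy/y$ is $O(\epsilon^2)$, and
$$\lambda Z_3'=\tfrac52\Pi+b\int\psi^+(\vartheta\rho-y\xi'g)\frac{dy}y+\int\Theta^+\big(\vartheta\lambda^2u_{tt}-by\xi'V\big)dy.$$
The terms containing $b$ are $O(\sqrt{\Pi\Gamma}+\Gamma)$. In the remaining term, write $\lambda^2u_{tt}=g_{yy}+g_y/y+O(|g|/y^2)$. Integrate by parts using $y\Theta^+_y=2\Theta^+-\vartheta g$. By Hardy's inequality the result is $O(K)$. Thus
$$S^2\preceq K+\Gamma.\tag{d}$$

Together, (a)–(d) give $K+S^2\preceq\Gamma+\sqrt{(K+S^2)\Gamma}$. By Young's inequality, $K\preceq\Gamma$. Inserting this in (2.6), we obtain a function $Z=Y_0+O(1)$ with $Z'\ge\epsilon$.

Finally, $X=\int\zeta\,y\rho\,u\,dr$ is bounded, and
$$X'=Y_0-b\int\zeta(1+\kappa)y\rho u\,dy=Z+O(1).$$
Therefore $C\ge X(T)-2X(T/2)+X(0)\ge\epsilon T^2/4-CT$, so $T\lesssim1/\epsilon$. Theorem 1 is proved. ∎

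## 3. Tools for the constructions

From now on $k\ge2$. Put $\phi=k\rho$, $\Lambda_0=1+y\partial_y$, $h_{\underline\lambda}=\lambda^{-1}h(\cdot/\lambda)$ and $\mathcal L_\lambda=-\Delta+r^{-2}f'(Q_\lambda)$. Then $\mathcal L_\lambda\ge0$, $\mathcal L_\lambda\phi_{\underline\lambda}=0$ and $\langle\Lambda_0\phi,\phi\rangle=0$.

We use the standard coercivity estimate [J, JL5]. If $r\mathcal Z\in L^2$ and $\langle\mathcal Z,\phi\rangle\ne0$, then $\langle\mathcal L_\lambda g,g\rangle\ge c_{\mathcal Z}\|g\|_H^2$ whenever $\langle g,\mathcal Z_{\underline\lambda}\rangle=0$.

Suppose $u=Q_\lambda+z+g$ solves (1.1). Put $v=u_t-z_t$ and $\mathcal R=z_{tt}-\Delta z+r^{-2}f(z)$. Then
$$g_t=v+\lambda'\phi_{\underline\lambda},\qquad v_t=-\mathcal L_\lambda g+r^{-2}(\mathcal N-\mathcal I-\mathcal J)-\mathcal R,\tag{3.1}$$
where
$$\mathcal I=-k^2(\sin2Q_\lambda\sin^2z+\rho^2\sin2z),\qquad|\mathcal J|\lesssim|z|(\rho+|z|+|g|)|g|.$$
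Let $\omega=2k^3\|\phi\|_2^{-2}\int_0^\infty\rho^3y^{k-1}dy>0$. For any $c\in\mathbb R$,
$$\frac{\langle\phi_{\underline\lambda},r^{-2}\mathcal I\rangle}{\|\phi\|_2^2}=-\omega c\lambda^{k-1}+O\Big(\frac1\lambda\int\big(\rho^3|z-cr^k|+\rho^2z^2\big)\frac{dr}r\Big).\tag{3.2}$$

For $R\ge1$ let $q=y/(1+y/R)$ and $\mathsf A_\lambda g=qg_r+\frac12(q_r+q/r)g$. This operator is antisymmetric, and
$$|\mathsf A_\lambda g|+|\lambda(\partial_\lambda\mathsf A_\lambda)g|\lesssim\min(R,r/\lambda)\,(|g_r|+|g|/r).\tag{3.3}$$

**Lemma 3.1.** $\ \langle\mathcal L_\lambda g,\mathsf A_\lambda g\rangle-\frac12\langle(\partial_\lambda\mathcal L_\lambda)g,g\rangle\ge-C(R\lambda)^{-1}\|g\|_H^2.$

*Proof.* Take $\lambda=1$, $W=-2k^2\rho^2/y^2$, $x=y/R$ and $\varpi=1/(1+x)$. Then $q'=\varpi^2$ and $q/y=\varpi$. The left side equals
$$\int\Big[\varpi^2g_y^2+\Big(\frac{k^2\varpi}{y^2}-\frac14\Delta(\varpi+\varpi^2)+W+\frac{y-q}2W'\Big)g^2\Big]y\,dy.$$
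Subtracting $\langle\mathcal L_1(\varpi g),\varpi g\rangle\ge0$ leaves
$$\int\Big[\frac{x\varpi^2}{y^2}\Big(k^2-\frac14+\frac{x\varpi^2}2\Big)+(1-\varpi^2)W+\frac{y-q}2W'\Big]g^2y\,dy.$$
The first term in the bracket is nonnegative, and the others are $O(R^{-1}y^{-2})$. ∎

The next lemma allows us to insert bubbles one at a time. It shows that regularity at the axis requires regularity of the data only on one incoming strip, uniformly in the initial time.

**Lemma 3.2.** *There is $\epsilon_0>0$ with the following property. Let $u$ be a smooth solution on $[s,0]$, $s\le-2$, with $u(t,0)=0$ and energy at most $A$. Assume that*

1. *$\|\vec u(t)\|_{\mathcal E(1/A)}\le\epsilon_0$ for $-2\le t\le0$;*
2. *$|\partial_r^{j+1}u(s,r)|+|\partial_r^ju_t(s,r)|\le A_jr^{-1/2}$ for $|s+r|\le1$ and all $j\ge0$.*

*Then each $C^j$ norm of $u/r^k$ on $\{t\le0,\ |t|+r\le\frac14\}$ is bounded in terms of $j$, $A$ and $(A_i)$ only.*

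*Proof.* Take $\alpha\in C_c^\infty(-1,1)$ with $\alpha=\frac12$ on $[-\frac12,\frac12]$. Put
$$\alpha_\pm=\alpha(t+r)\pm\alpha(t-r),\qquad X=\alpha_+\partial_t+\alpha_-\partial_r+\frac{\alpha_-}{2r},\qquad\mathcal P=r^2\Box_k.$$
Conjugating by $\sqrt r$ turns $\mathcal P$ into $r^2(\partial_t^2-\partial_r^2)+k^2-\frac14$, which gives
$$\mathcal PX=X\mathcal P+\gamma\,(\mathcal P-k^2+\tfrac14),\qquad\gamma=2r\partial_r(\alpha_-/r).$$
The function $\gamma$ and its derivatives along $X$ are $O(\min(1,r^2))$.

For $m\ge1$, $w_m=X^mu$ is supported in the strip $|t+r|\le1$. Since $\mathcal Pu=f_3(u)$,
$$|\mathcal Pw_m|\le C\big(u^2|w_m|+W_m^3+\min(1,r^2)W_m\big),\qquad W_m=\sum_{j<m}|w_j|,$$
with $C$ depending on $m$ and $\sup W_m$. The function $w_0=u$ is bounded in terms of the energy.

We bound $\vec w_m$ in $L^\infty\mathcal E$, and $w_m$ in $\mathsf S([-2,0])$, by induction on $m$. At time $s$ the energy bound follows from assumption 2 and the equation. For $t\le-2$,
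$$\|\Box_kw_m\|_2\le C|t|^{-3/2}(1+\|w_m\|_H),$$
so Gronwall's inequality applies uniformly in $s$. On $[-2,0]$, assumption 1, small-data theory and finite speed of propagation bound $\|u\mathbf 1_{r\le3}\|_{\mathsf S}$. The Strichartz estimate on boundedly many subintervals completes the induction.

On $|t|+r\le\frac12$ we have $X=\partial_t$. There all $w_m=\partial_t^mu$ are bounded, vanish at $r=0$, and satisfy
$$(r\partial_r)^2w_m-k^2w_m=r^2w_{m+2}-\partial_t^mf_3(u).$$
Since $|u|\le\epsilon_0$ near $r=0$, the maximum principle gives $u=O(r)$. Induction on $m$ then gives $w_m=O(r)$. If all $w_m$ are $O(r^j)$, the right sides are $O(r^{j+2})$, so $w_m=O(r^{\min(j+1,k)})$. Thus all $\partial_t^m(u/r^k)$ are bounded. Elliptic regularity in $\mathbb R^{2k+2}$ finishes the proof. ∎

We reverse time and construct solutions that concentrate as $t\downarrow T_-\in\{0,-\infty\}$. Consider smooth solutions $U^s$ on $[s,t_*]$, for a sequence $s\downarrow T_-$, with $U^s(t,0)=0$ and bounded energies. Suppose that:

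**(F1)** For each compact $I\subset(T_-,t_*]$ there is $r_0>0$ such that $\|\vec U^s(t)\|_{\mathcal E(r_0)}\le\epsilon_0$ for all $t\in I$ and $s\le t$.

Then the $U^s$ are locally bounded in $\mathsf S$. A subsequence converges locally uniformly on $r>0$, and weakly in the local energy norms at each time. The limit solves (1.1) with $r^{-2}f_3(u)$ locally in $L^1L^2$. It is therefore a finite-energy solution on $(T_-,t_*]$.

## 4. Proof of Theorem 2

Let $k\ge3$.

### 4.1 A small wave that exerts a net force

**Lemma 4.1.** *For small $\varepsilon>0$ there is a smooth global solution $\Psi=r^kw$ of (1.1), vanishing for $t+r\le1$, such that*
$$|\partial_{t,r}^\alpha w|\le C_\alpha\varepsilon\langle|t|+r\rangle^{-k-\frac12}\langle|t|-r\rangle^{-k-\frac12-|\alpha|},\qquad I:=-\int_{\mathbb R}w(t,0)\,dt\simeq\varepsilon^3.\tag{4.1}$$

*Proof.* We use conformal compactification, as in [C]. Let $T\pm R=2\arctan(t\pm r)$ and $\Omega=\cos T+\cos R=2\langle t+r\rangle^{-1}\langle t-r\rangle^{-1}$. Write $f_3(x)=x^3\Xi(x^2)$ with $\Xi$ entire, and $w=\Omega^{k+1/2}\tilde w$. Since $r\Omega=\sin R$, equation (1.1) becomes
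$$\big(\partial_T^2-\Delta_{\mathbb S^{2k+2}}+(k+\tfrac12)^2\big)\tilde w=\Omega(\sin R)^{2k-2}\,\tilde w^3\,\Xi\big(\Omega(\sin R)^{2k}\tilde w^2\big).$$
The nonlinearity is smooth on the whole cylinder.

Let $\mathcal W$ be the space of free waves $\Phi=r^k\Omega^{k+1/2}\tilde w_0$, where $\tilde w_0$ is a smooth radial solution of the linear equation whose data at $T=-\pi/2$ vanish for $R\le\pi/2$. This vanishing is equivalent to $\Phi=0$ on $\{t+r\le0\}$. Translations and dilations extend to conformal diffeomorphisms of the cylinder. So $\mathcal W$ is invariant under dilations and forward time translations.

The nonlinear solution with $\varepsilon$ times the data of $\tilde w_0$ equals $\varepsilon\tilde w_0+O(\varepsilon^3)$ in every $C^j(|T|\le\pi)$. It vanishes for $t+r\le0$ and obeys the pointwise bounds in (4.1).

The function $\bar w=\int w\,dt$ decays at infinity and solves $-\Delta_{\mathbb R^{2k+2}}\bar w=r^{-k-2}\int f_3(\Psi)\,dt$. Hence
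$$\bar w(0)=\frac1{2k}\iint f_3(\Psi)r^{-k-1}dr\,dt=\frac k3\varepsilon^3\,\mathcal C(\Phi,\Phi,\Phi)+O(\varepsilon^5),$$
where $\mathcal C(\Phi_1,\Phi_2,\Phi_3)=\iint\Phi_1\Phi_2\Phi_3\,r^{-k-1}dr\,dt$.

We claim that $\mathcal C$ does not vanish on $\mathcal W$. Take $0\ne\Phi=r^kw_0\in\mathcal W$. By its Fourier representation, a radial free wave is determined by its values on the axis. So $w_0(t_1,0)\ne0$ for some $t_1>0$. For $\Phi_h=\Phi((t-t_1)/h,r/h)\in\mathcal W$, dominated convergence gives
$$h^{-1}\mathcal C(\Phi,\Phi_h,\Phi_h)\to w_0(t_1,0)\iint\Phi^2\,\frac{dr}r\,dt\ne0\qquad(h\to0).$$
By polarization and oddness, some $\Phi\in\mathcal W$ has $\mathcal C(\Phi,\Phi,\Phi)<0$. Take the corresponding $\Psi$ and translate it by $1$ in time. ∎

### 4.2 Inserting a bubble

Take $t_*<0$ if $T_-=-\infty$. We say that a sequence $U^s$ as in Section 3 is a *family with pattern $\iota$* if it satisfies (F1) and the following two conditions.

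**(F2)** For each compact $I\subset(T_-,\infty)$, all $s$ close enough to $T_-$, and all $j\ge0$,
$$|\partial_r^{j+1}U^s(s,r)|+|\partial_r^j\partial_tU^s(s,r)|\le C_{I,j}\,r^{-1/2}\quad\text{when }s+r\in I.$$

**(F3)** There are continuous scales $\lambda_j(t)$, independent of $s$, such that with $\lambda_{N+1}=|t|$,
$$\sup_{s\le t}\Big\|\vec U^s(t)-\Big(\sum\iota_jQ_{\lambda_j(t)},0\Big)\Big\|_{\mathcal E(|t|/2)}+\sum\frac{\lambda_j}{\lambda_{j+1}}\to0\quad\text{as }t\to T_-.$$

**Proposition 4.2.** *If there is a family with pattern $\iota$, there is one with pattern $(+1,\iota)$.*

This implies Theorem 2. Start from $U^s=0$ and use $u\mapsto-u$ to reach every pattern. The limit solution inherits (F3), which is (1.2) with time reversed. If $T_-=0$, the limit concentrates energy and so blows up. If $T_-=-\infty$, rescalings of Lemma 3.2 cover every compact set, so the limit is smooth.

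*Proof of Proposition 4.2.*

**Step 0: parameters.** By Lemma 3.2, for each $t_1>T_-$ there is $A(t_1)$, nonincreasing in $t_1$, such that for all $s$ and all $t\ge\max(s,t_1)$,
$$|U^s|+r|U^s_r|+|U^s_t|\le A(t_1)r^k\quad\text{for }r\le1/A(t_1).\tag{4.2}$$
The finitely many $s$ not close to $T_-$ are covered by smoothness. Enlarge $A$ so that $|U^s|\le A(t_1)r^k$ for all $r$, and so that $A(t)\ge1/\lambda_1(t)$.

Choose times $t_p\downarrow T_-$, infinitely many of which are starting times $s$, such that
$$\tau_p:=t_{p-1}-t_p\ge p^{-2},\qquad 0<t_*-t_p\le p,\qquad A(t_p)\le p.$$
To do this, list the starting times as $s_1>s_2>\cdots$ and set $t_{p_i}=s_i$ for rapidly increasing $p_i$. Then divide $[s_{i+1},s_i]$ into intervals of lengths proportional to $p^{-2}$, for $p_i<p\le p_{i+1}$.

Put
$$a=\frac1{k-1}\le\frac12,\qquad\beta_p=e^{-3^p},\qquad\ell_p=\sum_{m>p}\beta_m\tau_m.$$
The new bubble will follow the continuous scale $\bar\lambda(t)=\ell_p+\beta_p(t-t_p)$, $t\in[t_p,t_{p-1}]$. Note that $\bar\lambda/\lambda_1\to0$.

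Apply Lemma 4.1 with $\varepsilon=p^{-2}$, obtaining $\Psi^{(p)}=r^kw_p$ and $I_p$. Define $L_p$ and the $p$-th pulse by
$$\omega I_p(\ell_p/L_p)^{k-1}=\beta_p,\qquad\Psi_p(t,r)=\Psi^{(p)}\big((t-t_p)/L_p,\,r/L_p\big).$$
By (4.1),
$$\|\vec\Psi_p\|_{\mathcal E}\lesssim p^{-2},\qquad\|\Psi_p\|_2\lesssim L_p,\qquad\int\|\Psi_p^2/r\|_\infty dt\lesssim1,\tag{4.3}$$
$$\sum_{m>p}|\Psi_m|\lesssim r^k\quad\text{on }\{t\ge t_{p+1},\ t+r\ge t_p\}.\tag{4.4}$$

Fix a large $p_0$ and a starting time $s=t_n$ with $n>p_0$. For $p_0<p\le n+1$ put $z_p=U^s+\sum_{p\le m\le n}\Psi_m$. Let $u_p$ be the solution with data $\vec u_p(t_n)=\vec z_p(t_n)+(Q_{\ell_n},0)$.

**Claim.** *For $p_0<p\le n$, the solution $u_p$ exists on $[t_n,t_{p-1}]$. For each $t\in[t_p,t_{p-1}]$ there is $\lambda$ with*
$$|\lambda/\bar\lambda(t)-1|\le\beta_p^{a/3},\qquad\|\vec u_p(t)-\vec z_p(t)-(Q_\lambda,0)\|_{\mathcal E(t_*-t)}\le\beta_p^{2/3}.\tag{4.5}$$

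We use downward induction on $p$. For $p=n+1$, (4.5) holds trivially at $t=t_n$.

In the inductive step, translate time so that $t_p=0$. Write $\beta,\ell,L,\tau$ without the index, and put $\sigma=\ell/L$ and $\theta=L+|t|$. We write $X\lessapprox Y$, or $X=\tilde O(Y)$, for $|X|\le\exp(Cp^C)Y$ with $C$ independent of $p$ and $n$. For $p_0$ large, such factors are smaller than any fixed negative power of $\beta$. Up to such factors, $\ell$, $\sigma$ and $L$ equal $\beta^3$, $\beta^a$ and $\beta^{3-a}$. Also $\log(1/\beta)\lessapprox1$.

**Step 1: the pulse arrives intact.** The function $e_p=u_p-u_{p+1}-\Psi_p$ has zero data at $t_n$. By finite speed of propagation it vanishes for $t+r\le L$. In particular $u_p=u_{p+1}$ near the axis for $t\le0$, so $u_p$ exists up to $t=0$.

Consider the strip $t\le0$, $L\le t+r\le t_*$. It has width at most $p$, and $r\ge\theta$ on it. There
$$|\sin u_{p+1}|\le C\sigma^k\mathbf 1_{t\ge t_{p+1}}+Cp^C\min(1,r^2).$$
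For $t\ge t_{p+1}$ this follows from (4.2), (4.4) and the induction hypothesis. For earlier times it holds because $r\ge\tau_{p+1}$. By (1.3),
$$r^2|\Box_ke_p|\lesssim|\sin u_{p+1}|\,(|\Psi_p|+|e_p|)+(\Psi_p^2+e_p^2)|e_p|.$$
Put $\mathsf e=\|\vec e_p(t)\|_{\mathcal E(t_*-t)}$. While $\mathsf e\le\beta$, the $L^2$ norm of $\Box_ke_p$ on the strip is at most a constant times
$$\frac{\sigma^k}\theta\mathbf 1_{t\ge t_{p+1}}+\frac{p^C(L+\mathsf e)}{\langle t\rangle^{3/2}}+\|\Psi_p^2/r\|_\infty\mathsf e+\min(\theta^{-1},p\theta^{-3/2})\beta^2\mathsf e.$$
The energy inequality in the cone and Gronwall's inequality give
$$\mathsf e(t)\lessapprox\sigma^k+L\lessapprox\beta^{1+a}\qquad(t\le0).\tag{4.6}$$

Since $\beta_{p+1}=\beta^3$, at $t=0$ we now have $|\lambda/\ell-1|\le\beta^a$ and $\|\vec u_p-\vec z_p-(Q_\lambda,0)\|_{\mathcal E(t_*)}\lessapprox\beta^{1+a}$. Modify the data smoothly for $r>t_*$ so that this bound holds in $\mathcal E$. The resulting solution $u$ equals $u_p$ in the cone $t+r\le t_*$, so it suffices to study $u$ on $[0,\tau]$.

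**Step 2: the pulse sets the speed.** Let $z=z_p$ and $c(t)=L^{-k}w_p(t/L,0)$. From (4.1)–(4.4), on $[0,\tau]$,
$$\begin{gathered}|z|\lessapprox\min(1,(r/\theta)^k),\qquad|z-cr^k|\lessapprox r^k+(r/\theta)^{k+1},\\|z_t|\lessapprox r^k\theta^{-k-1}\ \text{ for }r\le\theta/p^4,\qquad\|z_t\|_2\le C,\\\int_0^\tau\|z^2/r\|_\infty dt\le Cp^C,\qquad\|\mathcal R\|_2\lessapprox L.\end{gathered}\tag{4.7}$$
For the last bound, (1.3) bounds $r^2|\mathcal R|$ by products of distinct summands of $z$. In each product one factor is $\tilde O(r^2)$, and the other is a pulse, estimated in $L^2$ by (4.3).

Since $k\ge3$, we have $r\phi\in L^2$. We can therefore modulate:
$$u=Q_\lambda+z+g,\qquad u_t=z_t-b\phi_{\underline\lambda}+\dot g,\qquad\langle g,\phi_{\underline\lambda}\rangle=\langle\dot g,\phi_{\underline\lambda}\rangle=0.$$
Put $\mathsf g=\|(g,\dot g)\|_{\mathcal E}$. Initially $|\lambda/\ell-1|\lessapprox\beta^a$ and $|b|+\mathsf g\lessapprox\beta^{1+a}$. We bootstrap the bounds
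$$\tfrac12\le\lambda/\bar\lambda\le2,\qquad|b|\le\beta^{1-a/10},\qquad\mathsf g\le\beta^{1+a/2}.\tag{4.8}$$
They imply $\lambda/\theta\le2\sigma$ and $\int dt/\lambda\lessapprox1/\beta$. Also $\int dt/\theta\lessapprox1$, and by (4.7),
$$\|(\rho^2|z|+\rho z^2)/r\|_2+\lambda\|\rho z/r\|_\infty\lessapprox\sigma^k\lessapprox\beta^{1+a}.\tag{4.9}$$

Differentiating the first orthogonality condition gives $|\lambda'-b|\lesssim|b|\mathsf g$. Differentiating the second, and using (3.1) and (3.2), gives
$$|b'+\omega c\lambda^{k-1}|\lessapprox\lambda^{k-1}+\frac{\sigma^k}\theta+L+\frac{(\sigma^k+|b|+\mathsf g)\mathsf g}\lambda.$$
The integral of the right side is $\tilde O(\beta^{1+2a/5})$.

Because $1-a\ge a$, the scale barely moves while the pulse acts:
$$|\lambda(Lx)/\ell-1|\lessapprox\beta^a+\beta^{1-a/10}x/\sigma\lessapprox\beta^{9a/10}\langle x\rangle.$$
Since $|w_p(x,0)|\lesssim\langle x\rangle^{-2k-1}$, it follows that
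$$b(t)=-\omega\sigma^{k-1}\int_0^{t/L}w_p(x,0)\,dx+\tilde O(\beta^{1+2a/5}).$$
By the definition of $L$,
$$|b-\beta|+|\lambda'-\beta|\lessapprox\beta(L/\theta)^2+\beta^{1+2a/5}.$$
Using $\beta L\lessapprox\beta^a\ell$, we conclude that
$$|b|\lessapprox\beta,\qquad|\lambda/\bar\lambda-1|+\int\frac{|\lambda'-\beta|}\lambda\,dt\lessapprox\beta^{2a/5}.\tag{4.10}$$

**Step 3: the energy estimate.** By (3.1),
$$g_t=\dot g+(\lambda'-b)\phi_{\underline\lambda},\qquad\dot g_t=-\mathcal L_\lambda g+r^{-2}f_3(g)+\mathcal S+b'\phi_{\underline\lambda}+\mathcal T,$$
where $\mathcal S=-b^2\lambda^{-1}(\Lambda_0\phi)_{\underline\lambda}-r^{-2}\mathcal I$ and $\mathcal T$ collects the remaining terms. Using $\mathcal N=f_3(g)+O(\rho g^2)$ and (4.7)–(4.10), we get
$$\begin{gathered}\|\mathcal T\|_2\le C\|z^2/r\|_\infty\mathsf g+\tilde O\big(L+\beta^{1+a/2}\mathsf g/\lambda\big),\\\|r\mathcal S\|_2+\lambda|b'|\lessapprox\beta^{1+a},\qquad\|r\mathcal S_t\|_2\lessapprox\beta^{1+a}(\beta/\lambda+1/\theta).\end{gathered}$$
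In the last bound, the term $(\rho|z|+\rho^2)|z_t|$ from $\mathcal I_t$ is estimated pointwise for $r\le\theta/p^4$. Elsewhere we use $\|z_t\|_2\le C$.

Take $R=\beta^{-1/2}$ in $\mathsf A_\lambda$, and define
$$\mathcal H=\tfrac12\|\dot g\|_2^2+\tfrac12\langle\mathcal L_\lambda g,g\rangle-\int\!\!\int_0^gf_3(x)\,dx\frac{dr}r-\langle\mathcal S,g\rangle+\beta\langle\dot g,\mathsf A_\lambda g\rangle.$$
Coercivity gives $\mathsf g^2\le C\mathcal H+\tilde O(\beta^{2+2a})$. Also $\mathcal H(0)=\tilde O(\beta^{2+2a})$. With $\mathcal S_1=\mathcal S+r^{-2}f_3(g)$,
$$\begin{aligned}\mathcal H'={}&\tfrac{\lambda'}2\langle(\partial_\lambda\mathcal L_\lambda)g,g\rangle-\beta\langle\mathcal L_\lambda g,\mathsf A_\lambda g\rangle+\langle\mathcal T,\dot g+\beta\mathsf A_\lambda g\rangle-\langle\mathcal S_t,g\rangle\\&-(\lambda'-b)\langle\phi_{\underline\lambda},\mathcal S_1\rangle+\beta\langle\mathcal S_1+b'\phi_{\underline\lambda},\mathsf A_\lambda g\rangle\\&+\beta\big\langle\dot g,\ \lambda'(\partial_\lambda\mathsf A_\lambda)g+(\lambda'-b)\mathsf A_\lambda\phi_{\underline\lambda}\big\rangle.\end{aligned}$$
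Lemma 3.1 bounds the first two terms above by $C(|\lambda'-\beta|+\beta^{3/2})\mathsf g^2/\lambda$. By (3.3), $\|\mathsf A_\lambda g\|_2\lesssim R\mathsf g$ and $|\langle h,\mathsf A_\lambda g\rangle|\lesssim\|rh\|_2\mathsf g/\lambda$. Hence
$$\mathcal H'\le\Big[C\|z^2/r\|_\infty+\tilde O\Big(\frac{|\lambda'-\beta|+\beta^{1+a/2}}\lambda\Big)\Big]\mathsf g^2+\tilde O\Big(L+\beta^{1+a}\Big(\frac\beta\lambda+\frac1\theta\Big)\Big)\mathsf g.$$
The coefficient of $\mathsf g^2$ has integral at most $Cp^C$. The coefficient of $\mathsf g$ has integral $\tilde O(\beta^{1+a})$. Gronwall's inequality gives $\mathsf g\lessapprox\beta^{1+a}$.

Together with (4.10), this strictly improves (4.8). No energy concentrates while (4.8) holds, so $u$ exists on $[0,\tau]$. The bounds (4.5) follow, which proves the Claim.

**Step 4: the new family.** Undo the time translation and let $u^s=u_{p_0+1}$ on $[s,t_{p_0}]$. On $[t_p,t_{p-1}]$ we have $u^s=u_p+\sum_{p_0<m<p}(\Psi_m+e_m)$. Both $\Psi_m$ and $e_m$ vanish for $t+r\le t_m$. So (4.3), (4.5) and (4.6) give, for $0<r_0\le t_*-t$,
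$$\|\vec u^s(t)-\vec U^s(t)-(Q_{\bar\lambda(t)},0)\|_{\mathcal E(r_0)}\le C\sum_{m>p_0,\ t_m\le t+r_0}m^{-2}.$$
With (4.2), this proves (F1) for $p_0$ large. Taking $r_0=|t|/2$ proves (F3). The energies are bounded by (4.3).

For (F2), note that for $t\le t_m$, (4.1) gives
$$|\partial^\alpha\Psi_m|\le C_\alpha L_m^{1/2-|\alpha|}\,r^{-1/2}\big\langle(t+r-t_m)/L_m\big\rangle^{-k-\frac12-|\alpha|}.$$
When $t+r\in I$, this is $O(L_m^{k+1}r^{-1/2})$ for all but finitely many $m$, so the sum over $m$ is $O(r^{-1/2})$. The term $Q_{\ell_n}$ also satisfies (F2), since $r$ is bounded below there. ∎

## 5. Proof of Theorem 3

Let $k=2$ and $c_0=\sqrt\omega/2$. We prove the following by induction on $N$.

**$(H_N)$** For every $\delta>0$ and $s\le-1$ there are a smooth solution $U^s$ on $[s,0]$ and $C^1$ scales $\mu_1<\dots<\mu_N\equiv1$ such that $|\mu_j'|\le\delta$ and
$$\Big\|\vec U^s(t)-\Big(\sum(-1)^jQ_{\mu_j(t)},0\Big)\Big\|_{\mathcal E}+\sum_{j<N}\frac{\mu_j}{\mu_{j+1}}\le\delta e^{c_0t}.$$
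The data are $\vec U^s(s)=\sum(-1)^j(Q_{\mu_j},-b_j\phi_{\underline{\mu_j}})$ with $|b_j|\le\delta$. On compact time intervals, $\mu_1$ is bounded below uniformly in $s$.

For small $\delta$, (F1) holds, and the limit $s\to-\infty$ gives Theorem 3 after time reversal. For $N=1$ take $U^s=-Q$. Now assume $(H_N)$ and put $z=U^s$ and $\mu=\mu_1$. Below, $o(1)$ refers to $\delta\to0$, uniformly in $s$ and $t$.

**The background.** The data satisfy the scale-invariant bounds $|\partial_r^{j+1}z|+|\partial_r^jz_t|\le C_jr^{-j-1}$. So Lemma 3.2 applies at time $t$ and scale $\mu(t)$, with uniform constants. If $t-s<2\mu(t)$, we use instead that the rescaled data are $C^\infty_{\rm loc}$-close to $(-Q,0)$. By compactness, the rescaled $z/r^2$ tends to $-Q/r^2$ in $C^\infty$ near the origin. Thus
$$|z|\lesssim\min\Big(1,\frac{r^2}{\mu^2}\Big),\qquad\Big|z+\frac{2r^2}{\mu^2}\Big|\le o(1)\frac{r^2}{\mu^2}+C\frac{r^3}{\mu^3},\qquad\|z_t/r\|_2=\frac{o(1)}\mu.\tag{5.1}$$

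**The bootstrap.** Write $\nu=\lambda/\mu$. Take data $\vec u(s)=\vec z(s)+(Q_\lambda,-\sqrt\omega\,\nu\phi_{\underline\lambda})$ with $0<\nu(s)\le\delta$. Decompose $u$ as in (3.1), with $\langle g,\mathcal Z_{\underline\lambda}\rangle=0$, where $\mathcal Z$ is $\phi$ smoothly truncated at $y=R_1$. While $\nu\le2\delta$, we bootstrap
$$\|v\|_2\le A\nu,\qquad\|g\|_H\le B\nu.$$
The constants $A,R_1,B,R$ are chosen large in this order, and then $\delta$ is chosen small.

Let $b=-\|\phi\|_2^{-2}\langle v,\phi_{\underline\lambda}+\mathsf A_\lambda g\rangle$. Differentiating the orthogonality condition gives $\lambda'=b+O(A/R_1+o(1))\nu$. Moreover,
$$\|\phi\|_2^2\,b'=-\langle v_t,\phi_{\underline\lambda}+\mathsf A_\lambda g\rangle+\lambda'\big\langle v,\ \lambda^{-1}(\Lambda_0\phi-\mathsf A_1\phi)_{\underline\lambda}-(\partial_\lambda\mathsf A_\lambda)g\big\rangle.$$
Insert (3.1) and estimate the terms as follows.

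- The terms quadratic in $g$ and free of $z$ form the expression in Lemma 3.1. They are at least $-CB^2\nu^2/(R\lambda)$.
- By (3.2) and (5.1), $\langle\phi_{\underline\lambda},r^{-2}\mathcal I\rangle=(2\omega+o(1))\|\phi\|_2^2\,\nu^2/\lambda$.
- The term with $\Lambda_0\phi-\mathsf A_1\phi$ is small compared with $\nu^2/\lambda$, since $\|\Lambda_0\phi-\mathsf A_1\phi\|_2\to0$ as $R\to\infty$.
- All other terms are $O_{A,B,R}(\nu^3/\lambda)$, by (3.3) and (5.1).

Therefore
$$\mu b'\ge\tfrac32\omega\nu,\qquad|\mu\nu'-b|+|\lambda'-b|\le\tfrac14\sqrt\omega\,\nu.$$
Initially $b=\sqrt\omega\,\nu$, and $(b-\sqrt\omega\,\nu)'>0$ whenever equality holds. Hence $b\ge\sqrt\omega\,\nu$, and
$$c_0\nu\le\mu\nu'\le CA\nu,\qquad c_0\nu\le\lambda'\le CA\nu.\tag{5.2}$$

**The energy.** With $\Phi=Q_\lambda+z$, put
$$\mathcal H=\tfrac12\|v\|_2^2+\tfrac12\|g_r\|_2^2+\int\!\!\int_0^g\big(f(\Phi+x)-f(\Phi)\big)dx\frac{dr}r.$$
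Since $\|r^{-2}\mathcal I\|_2\lesssim\nu/\mu$, (5.1) gives
$$\mathcal H'=-\langle v,r^{-2}\mathcal I\rangle+\lambda'\big\langle\phi_{\underline\lambda},r^{-2}(f'(\Phi)-f'(Q_\lambda))g\big\rangle+\int z_t\,O(g^2)\frac{dr}r\le CA\frac{\nu^2}\mu.$$
Integrating with (5.2) yields $\mathcal H\le CA\nu^2$. Likewise $\|g\|_2\le\int\|g_t\|_2\,dt\le CA\lambda$.

The form $\mathcal Q(g)=\|g_r\|_2^2+\langle r^{-2}f'(\Phi)g,g\rangle$ has two lower bounds:
$$\mathcal Q(g)\ge-o(1)\|g\|_H^2,\qquad\mathcal Q(g)\ge c_{R_1}\|g\|_H^2-C\mu^{-2}\|g\|_2^2.$$
For the first, separate the bubbles by a partition $\sum\chi_j^2=1$ with $|r\chi_j'|=o(1)$, and use that each linearized operator is nonnegative. The second follows from coercivity and $|z|\lesssim r^2/\mu^2$.

Now $2\mathcal H=\|v\|_2^2+\mathcal Q(g)+O(\|g\|_H^3)$. The first bound gives $\|v\|_2^2\le CA\nu^2$, and the second gives $\|g\|_H\le C(A,R_1)\nu$. This closes the bootstrap.

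**The choice of $\nu(s)$.** By (5.2), $\nu'>0$. If $\nu(s)$ is very small, then $\nu(0)<\delta$. If $\nu(s)$ is close to $\delta$, then $\nu$ reaches $\delta$ before time $0$. By continuous dependence, some value of $\nu(s)$ gives $\nu(0)=\delta$. Since $\mu\le1$, (5.2) then yields
$$\delta\exp\Big(-CA\int_t^0\frac{dt'}{\mu(t')}\Big)\le\nu(t)\le\delta e^{c_0t}.$$
Thus $-u$ satisfies $(H_{N+1})$ with a fixed multiple of $\delta$ in place of $\delta$. ∎
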